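\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\be}{\mathbf{e}}
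\newcommand{\Ssing}{\mathrm{SS}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Frob}{\mathrm{Frob}}

\begin{document}

\title[$p$-adic heights along Hecke orbits]{Non-vanishing of $p$-adic Heights along Hecke Orbits on Shimura Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a totally real field, parametrized by a Shimura curve whose quaternion algebra ramifies at a finite prime not above $p$. For all but finitely many primes $\fl$ of degree one, we prove Schneider's non-vanishing conjecture for a positive proportion of the twists of $A$ in the anticyclotomic $\fl$-tower, with a fixed auxiliary conductor. If no prime above $p$ splits in the CM field, we also show that $100\%$ of the Heegner points of prime conductor have non-zero $p$-adic height. We assume neither complex multiplication nor any condition on the reduction at $p$.
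\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $p$ is a rational prime, $F$ is a totally real field and $K/F$ is a CM extension with quadratic character $\eta$. We fix a quaternion algebra $B$ over $F$ which contains $K$ and splits at exactly one real place, and we write $X_U$ for its Shimura curve of level $U\subset\widehat B^\times$. Let $A/F$ be a simple quotient of the Jacobian of some $X_U$, with trivial central character. Then $M=\mathrm{End}^0(A)$ is a totally real field of degree $\dim A$. The images of the CM points by $K$ under the parametrizations $\pi:X_U\to A$ are the \emph{Heegner points} of $A$.

Fix a polarization of $A$, an embedding $\iota:M\hookrightarrow\CC_p$ and a cyclotomic $p$-adic height pairing on $A$. Any splittings of the Hodge filtrations are allowed; see \S\ref{subsec:metrics}. We write $(\,,\,)$ for the $\iota$-component of this pairing. Let $\fX(\fc)$ be the group of $\CC_p$-valued ring class characters of $K$ of conductor dividing $\fc$. We call a ring class character $\chi$ \emph{non-degenerate} if
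\[
(P_\chi,P_{\chi^{-1}})\neq0
\]
for some Heegner point $P$, where $P_\chi$ denotes the $\chi$-component of $P$. For the canonical height on an ordinary $A$ without complex multiplication, Schneider's conjecture \cite{Sch} predicts that this holds whenever $P_\chi\neq 0$.

For CM elliptic curves, the non-vanishing of $p$-adic heights in rank one is due to Bertrand \cite{Ber}, and Rubin deduced generic non-vanishing along the anticyclotomic $\ZZ_p$-extension in his appendix to \cite{AH}. Burungale and Disegni \cite{BD} extended the latter result to ordinary CM abelian varieties by means of Katz $p$-adic $L$-functions. Without complex multiplication much less is known. Disegni \cite{Dis2,Dis3} obtained generic non-vanishing in certain families through an exceptional zero, using the non-vanishing of the $\mathcal L$-invariant of a Tate curve. One can also compare the heights given by two different splittings. This settles the supersingular case for elliptic curves over $\QQ$ \cite{Kob}, but at an ordinary prime it only shows that one of two pairings is non-zero \cite{BPS,AKS}. Finally, the theorems of Cornut--Vatsal \cite{CV2} and Burungale \cite{Bur} give the non-vanishing of Heegner points and of their Abel--Jacobi images in anticyclotomic towers, but they say nothing about $p$-adic heights.

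In this article we prove non-vanishing theorems for the heights themselves, with no condition on $A$ at $p$. We need one condition on the curve:
\\\\
\textbf{(H.Ram.)} $B$ is ramified at a finite prime $\fq$ which does not divide $p$.
\\\\
For $F=\QQ$ this excludes only the classical modular curves. It is automatic if $[F:\QQ]$ is even and $A$ has good reduction above $p$.

In the following statement, $P(\fl)$ is the Heegner point of conductor $\fl$ attached to a parametrization $\pi$, and $\cO_\fc=\cO_F+\fc\,\cO_K$.

\begin{theorem}\label{thm:main}
Assume \textup{\textbf{(H.Ram.)}}.
\\\\
\textup{\textbf{(i)}} There is a non-zero ideal $\fc\subset\cO_F$ such that, for all but finitely many primes $\fl$ of degree one,
\begin{equation}\label{eqn:proportion}
\liminf_{n\to\infty}\ \frac{\#\{\chi\in\fX(\fc\fl^n):\chi\textup{ is non-degenerate}\}}{\#\fX(\fc\fl^n)}>0 .
\end{equation}
\textup{\textbf{(ii)}} Suppose that no prime above $p$ splits in $K$. Let $\pi$ be any non-zero parametrization, let $\fc$ be any ideal such that $\widehat\cO_\fc^\times$ fixes $\pi$, and let $d\geq1$. Then the following hold for a set of primes $\fl$ of density one:
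\begin{itemize}
\item[(a)] $(P(\fl),P(\fl))\neq0$;
\item[(b)] at least $d$ characters in $\fX(\fc\fl)$ are non-degenerate;
\item[(c)] the inequality \eqref{eqn:proportion} holds with this $\fc$.
\end{itemize}
\end{theorem}

For example, let $A/\QQ$ be an elliptic curve of conductor $N^+N^-$. Suppose that the primes dividing $N^+$ split in $K$, and that $N^->1$ is a square-free product of an even number of inert primes. If $p$ does not split in $K$, then (ii) applies with $\fc=(1)$.

\begin{corollary}\label{cor:Lp}
Assume \textup{\textbf{(H.Ram.)}}. Suppose that $A$ has no complex multiplication and has good ordinary reduction above $p$, and use the canonical height. Let $\chi$ be one of the non-degenerate characters given by Theorem~\ref{thm:main}.
\\\\
\textup{\textbf{(i)}} The $(\iota,\chi)$-component of $A(\overline F)\otimes\CC_p$ is a line, and it pairs perfectly with the $(\iota,\chi^{-1})$-component. The complex and the cyclotomic $p$-adic $L$-functions of $A_K\otimes\chi$ both have a simple zero at the centre.
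\\\\
\textup{\textbf{(ii)}} Let $K_\infty/K$ be a $\ZZ_p$-extension which is a union of subfields of ring class fields. Then the cyclotomic derivative of the $p$-adic $L$-function is non-zero at $\chi\psi$ for all but finitely many finite order characters $\psi$ of $\mathrm{Gal}(K_\infty/K)$.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} is proved in \S\S\ref{subsec:prime}--\ref{subsec:towers} and the corollary in \S\ref{subsec:Lp}. We do not prove Schneider's conjecture for a prescribed character, such as the trivial one. We do not compute the proportion in \eqref{eqn:proportion}, and we do not control $\fc$ when a prime above $p$ splits in $K$.
\end{remark}

Our main tool is Theorem~\ref{thm:hecke}. For a suitable $p$-adic height $h$ and a CM point $x$, it gives a formula
\[
\sum_{y\in T_\fl x}h(y)=f(\Frob_\fl)+c\,(\mathbf N\fl-1)\log_p\mathbf N\fl .
\]
Here $c$ is proportional to the degree of the line bundle defining $h$, and $f$ is a $p$-adic limit of combinations of Hecke eigenvalues. In the archimedean setting, the last term is the main term in Autissier's formula \cite{Aut}, and it dominates by its size. No term dominates $p$-adically. We separate the two terms by following them along the powers of a Frobenius element at $\fq$, where \textbf{(H.Ram.)} constrains $f$. A periodicity argument then spreads one non-zero height through an entire tower.

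The computation behind the last term is that of Zhang \cite[\S4]{Zha1} for the Hodge bundle. Our use of $p$-adic metrics follows \cite{MT,BMS}, and the approximation of functions on the ordinary locus by means of the Hasse invariant goes back to Serre and Katz \cite{Kat}.

\subsection*{Notation and hypotheses}
We assume \textbf{(H.Ram.)} from now on. We write $\varepsilon$ for the $p$-adic cyclotomic character, $\Frob$ for arithmetic Frobenius, and $\ell=\mathbf N\fl$. The letter $r$ denotes a rational prime, and $\ord_r(r)=1$. If $v$ embeds an extension of $F$ into $\CC_r$, then $u$ always denotes $v|_F$.

We use the following facts from \cite[Chapter~3]{YZZ}. A parametrization is a morphism $X_U\to A$ which sends the canonical class of each geometric component to a torsion point. After tensoring with $\QQ$, the parametrizations of all levels form an $M$-linear representation $\Pi$ of $\widehat B^\times/\widehat F^\times$. For each embedding $M\hookrightarrow \CC$, it becomes the finite part of an infinite-dimensional automorphic representation. The Hecke operator $T_\fl$ acts on spherical vectors by $a_\fl\in M$. The CM points are the points $x_g=[z_0,g]$, where $g\in\widehat B^\times$ and $z_0$ is fixed by $K^\times$. With a suitable normalization of the reciprocity map, $\sigma_a(x_g)=x_{ag}$ for $a\in\widehat K^\times$.

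Fix a maximal order $\cO_B$. We take $U=(1+N\widehat\cO_B)^\times$, where $N$ is divisible by $12p$, by the discriminant of $K$ and by the ramified primes of $B$. We also require that $\cO_K\subset\cO_{B,\fl}$ for $\fl\nmid N$, and we enlarge $N$ so that $U$ fixes the parametrizations in use. The letter $\fl$ denotes a prime not dividing $N$, and $G_{F,N}$ is the Galois group of the maximal extension of $F$ unramified outside $N\infty$.

\section{The local theory}

\subsection{Metrics and $p$-adic heights}\label{subsec:metrics}
Define $\lg_r:\CC_r^\times\to\CC_p$ by $\lg_p=\log_p$ (with $\log_pp=0$) and by $\lg_r=-\log_p(r)\ord_r$ for $r\neq p$.

Let $\cL$ be a line bundle on a projective variety over $F$. A \emph{metric} on $\cL$ consists of a $\CC_p$-valued function $\lambda_u$ on the non-zero $\CC_r$-vectors of $\cL$, for every $r$ and every $u:F\to\CC_r$, such that
\[
\lambda_u(ce)=\lg_r(c)+\lambda_u(e).
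\]
We require $\lambda_u$ to be continuous if $r=p$ and locally constant if $r\neq p$. For almost all $r$ it must be \emph{defined by a model}, meaning that it vanishes on the generators of a fixed integral model of $\cL$. Given a point $y$ and a non-zero vector $e\in\cL_y$, both defined over a finite extension $F_1/F$, set
\[
h_\cL(y)=-\frac1{[F_1:F]}\sum_r\ \sum_{v:F_1\to\CC_r}\lambda_u(ve).
\]
By the product formula this is independent of $e$ and $F_1$. It is invariant under $\mathrm{Gal}(\overline F/F)$.

Let $\cP$ be the Poincar\'e bundle on $A\times A^\vee$. For $r\neq p$ it carries the N\'eron metric. Over a field of semistable reduction, this metric is defined by a model on the identity components of the N\'eron models. For $r=p$, a splitting of the Hodge filtration determines a locally analytic metric which is additive for both group laws of $\cP$. The resulting height $\langle\,,\,\rangle=h_\cP$ is bilinear. Up to normalization it is the cyclotomic $p$-adic height pairing \cite{MT,Zar,Col}, and at good ordinary primes the unit root splittings give the canonical one. We take the splittings to be rational over a finite extension of $\QQ_p$, so that the pairing takes its values in such an extension.

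Let $\phi:A\to A^\vee$ be our polarization and let $\be\in M\otimes\CC_p$ be the idempotent attached to $\iota$. The pairing of the introduction is $(P,P')=\langle\be P,\phi\,\be P'\rangle$, extended $\CC_p$-bilinearly.

\subsection{Shimura curves and their reductions}
Set $X=X_U$, with Jacobian $J$ and canonical bundle $\Omega$. This curve is projective and connected over $F$, and its geometric components have a common genus at least $2$. Let $\cT$ be its tangent bundle with the zero section removed.

The correspondence $T_\fl$ is given by two \'etale maps $p_1,p_2:X(\fl)\to X$ of degree $\ell+1$, each bijective on geometric components. It therefore lifts to $\cT$. The ring $\TT=\ZZ[T_\fl:\fl\nmid N]$ acts on functions on $X$ and on $\cT$. It acts on metrized line bundles through $\mathrm{Nm}_{p_1}p_2^*$. We have $h_{t\cL}=t\,h_\cL$ and $t\Omega=\Omega^{\deg t}$, where $\deg T_\fl=\ell+1$.

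We record the facts about reduction that we need. Call $u:F\to\CC_r$ \emph{split} if the prime $\fr$ it induces splits in $K$. Let $B'$ be the totally definite quaternion algebra with the same invariants as $B$ at the finite primes other than $\fr$.
\\\\
\textbf{(S1)} (\cite{Car1}, \cite[\S10]{Jar}.) The curve $X$ has a smooth proper model $\cX$ over $\cO_F[1/N]$. The curve $X(\fl)$ has a regular model on which $p_1,p_2$ are finite and flat, and \'etale away from $\fl$. Its geometric fibre at $\fl$ is $C_1+C_2$, where $p_i$ maps $C_i$ isomorphically onto the fibre of $\cX$. The curves $C_1,C_2$ meet transversally, and they meet on every connected component.
\\\\
\textbf{(S2)} (\cite[\S\S7--11]{Car1}, \cite[\S3.1]{CV1}.) Let $r\mid N$ and let $u$ be split. Over the integers of a large finite extension of $\QQ_r$, the curve $X$ has a model $\cX_u$. It is finite over the smooth proper model $\cX_u^0$ of the curve whose level is maximal at $\fr$. Every $T_\fl$ extends to a finite \'etale correspondence on both models, preserving the supersingular points.

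The set $\Ssing$ of supersingular points of $\cX_u$ is a finite double coset space for $\widehat B'^\times$. The fibres of the reduced norm on it are its intersections with the connected components. The scheme $\cW_u=\cX_u\setminus\Ssing$ is smooth.

The special fibre is a union of smooth Hecke-stable curves $I_D$, indexed by $D\in\mathbb P^1(\cO_{F,\fr}/N)$ and meeting exactly along $\Ssing$. Each $I_D$ has one component in each geometric component of $X$. A unipotent element of $\GL_2(\cO_{F,\fr})$ fixing a lift of $D$ acts trivially on $I_D$. For every $v$ extending $u$, the point $vx_g$ reduces into $I_D\setminus\Ssing$, where $D$ is the class of one of the two eigenlines of $g_\fr^{-1}K^\times g_\fr$. We write $W_{u,D}$ for the affinoid over $\CC_r$ of points reducing into $I_D\setminus\Ssing$.
\\\\
\textbf{(S3)} (\cite{Car3,Zha2,BZ,Var}.) Let $r\mid N$ and let $u$ be non-split. Then the CM points lie in an open subspace of $X_{\CC_r}$ which is identified, Hecke-equivariantly, with
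\[
B'^\times\backslash\bigl(\mathcal M\times\widehat B^{\fr,\times}/U^\fr\bigr).
\]
Here $\mathcal M$ is the Lubin--Tate or Drinfeld curve of level $U_\fr$. The group $B_\fr'^\times$ acts continuously on $\mathcal M$ and on its rings of analytic functions \cite{Far}, hence also on its tangent vectors.
\\\\
Some of these references assume that the level away from the prime in question is sufficiently small. Since $12\mid N$, the group $U$ stays neat when any one of its components is enlarged to a maximal compact subgroup. The statements for $U$ therefore follow by passing to quotients by free actions of finite groups. (An automorphism of a smooth proper curve of genus at least $2$ with no fixed point on the generic fibre has none on the special fibre.)

\subsection{Hecke eigenvalues and the Frobenius at $\fq$}
By a \emph{representation} we mean a continuous $\rho:G_{F,N}\to\GL_2(\overline\QQ_p)$ such that $\varepsilon^{-1}\det\rho$ has finite order. An \emph{eigenfunction} of type $\rho$ is a function on which each $T_\fl$ acts by $\tr\rho(\Frob_\fl)$.

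By Jacquet--Langlands and \cite{Car2,Tay}, every system of Hecke eigenvalues on $J$, or on locally constant functions on $B'^\times\backslash\widehat B'^\times/U^\fr$, is of such a type. One-dimensional automorphic representations give the types $\psi\oplus\psi\varepsilon$.

For $u:F\to\CC_p$, let $\cR_u=\bigoplus_{j\geq0}H^0(X\otimes_u\CC_p,\Omega^j)$. We view it as an algebra of functions on $\cT(\CC_p)$. It separates points, because $\Omega^3$ and $\Omega^4$ are very ample.

\begin{lemma}\label{lem:tau}
There are $\tau\in G_{F,N}$ and an integer $Q>1$ prime to $p$, with $\varepsilon(\tau)=Q^2$, having the following property. Each $\cR_u$ is spanned by eigenfunctions of types $\rho$ for which $\rho(\tau)$ has eigenvalues $\{1,Q^2\}$ or $\{Q,Q\}$.
\end{lemma}

\begin{proof}
Choose an isomorphism $\CC_p\cong\CC$ carrying $u$ to the real place where $B$ splits. For $j=0$ we get finitely many types $\psi\oplus\psi\varepsilon$. For $j\geq1$, the space $H^0(\Omega^j)$ is spanned by vectors in unitary automorphic representations of $B^\times$ of weight $(2j,2,\dots,2)$ and level $U$.

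The central characters of these representations lie in a finite set independent of $j$. Since $B_\fq^\times/F_\fq^\times$ is compact, so do their components at $\fq$. The Jacquet--Langlands transfers of these components are special or supercuspidal. By local-global compatibility at $\fq\nmid p$ \cite[Th\'eor\`eme~A]{Car2}, a fixed lift of $\Frob_\fq$ has eigenvalues $\{\zeta,\zeta\,\mathbf N\fq\}$ or $\{\zeta\,\mathbf N\fq^{1/2},\zeta'\,\mathbf N\fq^{1/2}\}$, where $\zeta,\zeta'$ are roots of unity of bounded order. Take for $\tau$ a sufficiently divisible even power of this lift.
\end{proof}

\begin{defn}
Let $\cA_0$ be the space of continuous class functions $f:G_{F,N}\to\CC_p$ such that, for every $\sigma$, the sequence $n\mapsto f(\sigma\tau^n)$ satisfies the linear recurrence with polynomial $(Z-1)(Z-Q)^2(Z-Q^2)$. Let $\cA$ be the span of $\cA_0$, the traces of all representations, and the locally constant class functions. Put $\delta=(\varepsilon-1)\log_p\varepsilon$.
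\end{defn}

The space $\cA_0$ is closed under uniform limits. By the Cayley--Hamilton theorem, it contains the traces of the representations in Lemma~\ref{lem:tau}.

\begin{lemma}\label{lem:chebotarev}
Let $\mathbf f$ be a $d\times d$ matrix with entries in $\cA$ and let $\Delta\in\GL_d(\CC_p)$. Then $\det(\mathbf f+\delta\Delta)(\Frob_\fl)\neq0$ for a set of primes $\fl$ of density one.
\end{lemma}

\begin{proof}
Only finitely many representations and locally constant functions occur in $\mathbf f$. Replace $(\tau,Q)$ by a power, so that these functions are invariant under translation by $\tau$. We may also arrange that $\det\rho(\tau)=Q^2$ for these representations, and that $Q$ and the eigenvalues of each $\rho(\tau)$ are congruent to $1$ modulo $p^2$. A repeated eigenvalue then equals $Q$.

Fix $\sigma$. We get $\mathbf f(\sigma\tau^n)=\mathbf a_0(n)+nQ^n\mathbf b_0$, where $\mathbf b_0$ is constant and the entries of $\mathbf a_0(n)$ are combinations of exponentials $\alpha^n$ with $\alpha\equiv1\bmod p^2$. On the other hand,
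\[
\delta(\sigma\tau^n)=(\varepsilon(\sigma)Q^{2n}-1)(\log_p\varepsilon(\sigma)+2n\log_pQ).
\]
Thus $(\mathbf f+\delta\Delta)(\sigma\tau^n)=\mathbf a(n)+n\,\mathbf b(Q^n)$, where $\mathbf a$ has the same shape as $\mathbf a_0$ and $\mathbf b$ is a matrix of polynomials with $\mathbf b(0)=-2\log_p(Q)\Delta$. This last matrix is invertible.

The determinant is a polynomial in $n$ whose coefficients are combinations of exponentials. The coefficient of $n^d$ is $\det\mathbf b(Q^n)$, which is not identically zero. The functions $n^i\alpha^n$ are linearly independent, so the determinant is a non-zero convergent power series in $n\in\ZZ_p$. It therefore has finitely many zeros in $\ZZ_p$.

Let $Z_0\subset G_{F,N}$ be the zero set of $\det(\mathbf f+\delta\Delta)$. We have shown that $\{n\in\widehat\ZZ:\sigma\tau^n\in Z_0\}$ has measure zero for every $\sigma$. By Fubini's theorem, $Z_0$ has Haar measure zero. It is closed and stable under conjugation, so Chebotarev's theorem gives the lemma.
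\end{proof}

\section{Heights along Hecke orbits}

\subsection{The Hecke formula}
\begin{defn}
Let $\cL$ be a metrized line bundle on $X$ and let $x$ be a CM point. The pair $(\cL,x)$ is \emph{admissible} if the following hold after replacing $\cL$ by a positive power.
\begin{itemize}
\item[\textbf{(A1)}] For $r\nmid N$, the metric is defined by a line bundle on $\cX$.
\item[\textbf{(A2)}] If $r\mid N$, $r\neq p$ and $u$ is split, then on $\cW_u(\cO_{\CC_r})$ the metric is defined by a line bundle on $\cW_u$.
\item[\textbf{(A3)}] If $r=p$ and $u$ is split, there is a $D$ such that $vx\in W_{u,D}$ for all $v$ extending $u$, and $\cL$ has a nowhere vanishing analytic section $e$ on $W_{u,D}$ with $\lambda_u(e)=0$.
\end{itemize}
\end{defn}

By (S1) and (S2), admissibility is preserved by the action of $\TT$ on $\cL$. The pull-back of a Poincar\'e bundle to $X$ satisfies (A1) and (A2), provided that the abelian variety has good reduction outside $N$. Indeed, a morphism to an abelian variety extends to the smooth schemes $\cX$ and $\cW_u$ by the N\'eron property, and a multiple of it lands in the identity component.

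We now define an operator $t_0\in\TT$. If no prime above $p$ splits in $K$, set $t_0=1$. Otherwise, for each split $u:F\to\CC_p$, let $\ZZ[\Ssing]^0$ be the group of divisors supported on $\Ssing$ which have degree zero on every component. Fix a prime $\fl_0\nmid N$. The eigenvalues of $T_{\fl_0}$ on $J$ and on these groups come from cusp forms, so they differ from $\mathbf N\fl_0+1$. Evaluating the product of the characteristic polynomials at $T_{\fl_0}$ gives an element $t_1\in\TT$ of non-zero degree which kills $J$ and each $\ZZ[\Ssing]^0$. We set $t_0=t_1^2$.

Finally, define $T_\fl^{(n)}\in\ZZ[1/\ell][T_\fl]$ for all $n\in\ZZ$ by
\[
T_\fl^{(-1)}=0,\qquad T_\fl^{(0)}=1,\qquad T_\fl^{(n+1)}=T_\fl T_\fl^{(n)}-\ell\,T_\fl^{(n-1)}.
\]
Solving the recurrence shows that
\begin{equation}\label{eqn:symmetry}
T_\fl^{(n)}=-\ell^{\,n+1}\,T_\fl^{(-n-2)}.
\end{equation}
We call a sequence $\ZZ\to\CC_p$ \emph{almost periodic} if it is a uniform limit of periodic sequences.

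\begin{theorem}\label{thm:hecke}
Let $(\cL,x)$ be admissible and let $t\in t_0\TT$.
\\\\
\textup{\textbf{(i)}} There is an $f\in\cA$ such that, for every $\fl\nmid N$,
\[
(T_\fl\,t\,h_\cL)(x)=f(\Frob_\fl)+\deg(t)\,\frac{\deg\cL}{\deg\Omega}\,(\ell-1)\log_p\ell .
\]
\textup{\textbf{(ii)}} For every $\fl\nmid N$, the sequence $n\mapsto(T_\fl^{(n)}t\,h_\cL)(x)$ is almost periodic.
\end{theorem}

The proof occupies the rest of this section.

\subsection{Reduction to the canonical bundle}
Let $j:X\to J$ send $y$ to $(2g-2)y$ minus the canonical class of the component of $y$, where $g$ is the genus. This map commutes with $\TT$, and $j^*:J^\vee\to\mathrm{Pic}^0(X)$ is an isogeny. Since $X$ is connected over $F$, a line bundle on $X$ has the same degree on all geometric components. Hence there are $m\geq1$, $k\in\ZZ$ and $c\in J^\vee(F)$ with
\begin{equation}\label{eqn:iso}
(t\cL)^m\otimes j^*\cP_c^{-1}\cong\Omega^k,\qquad \frac km=\deg(t)\,\frac{\deg\cL}{\deg\Omega},
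\end{equation}
where $\cP_c$ is the line bundle on $J$ given by $c$. If a prime above $p$ splits, we take $c=0$, as we may because $t$ kills $J$.

Give $\cP_c$ the metric coming from any $p$-adic height pairing $\langle\,,\,\rangle_J$ on $J$. The isomorphism \eqref{eqn:iso} has a vertical divisor on $\cX$, which is the pull-back of a fractional ideal of the number field $H^0(X,\cO_X)$. After raising to a power and rescaling, we may assume that it extends to an isomorphism over $\cX$.

We have thus put a metric $(\lambda_u)$ on $\Omega^k$. For $\xi\in\cT(\CC_r)$ define $\Phi_u(\xi)=\lambda_u(\xi^{-k})$. Now fix a non-zero tangent vector $\xi$ at $x$, defined over a finite extension $F_1/F$. For $s\in\TT\otimes\QQ$, the cycle $s\xi$ on $\cT$ is rational over $F_1$. Hence
\begin{equation}\label{eqn:sum}
m\,(s\,t\,h_\cL)(x)=\langle s\,j(x),c\rangle_J-\frac1{[F_1:F]}\sum_r\ \sum_{v:F_1\to\CC_r}(s\Phi_u)(v\xi).
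\end{equation}

\subsection{The local terms away from $N$}
\begin{lemma}\label{lem:good}
Let $r\nmid N$. Then $(T_\fl-\ell-1)\Phi_u$ is zero unless $u$ induces $\fl$. In that case it is the constant $-k(\ell-1)\log_p(r)/e_\fl$, where $e_\fl$ is the absolute ramification index.
\end{lemma}

\begin{proof}
We have $\Phi_u=k\log_p(r)\ord$, where $\ord$ is the valuation of a tangent vector relative to the tangent bundle of $\cX$. If $u$ does not induce $\fl$, then $T_\fl$ is \'etale on the model and preserves $\ord$.

Suppose that $u$ induces $\fl$, and work on one connected component over the strict henselization at $\fl$. Let $\omega$ be the relative dualizing sheaf of the model of $X(\fl)$. Since $p_1$ is generically \'etale along $C_1$, we have $p_1^*\Omega=\omega(-aC_2)$ for some integer $a$. Restricting to $C_1$ and using adjunction gives
\[
\deg\Omega_{C_1}=\deg\Omega_{C_1}+(1-a)\,C_1\cdot C_2,
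\]
so $a=1$. By symmetry, $p_2^*\Omega=\omega(-C_1)$.

Transporting a vector at $y$ through a point $z\in p_1^{-1}(y)$ therefore changes $\ord$ by $(C_1-C_2)\cdot z$. The push-forwards $p_{1*}C_1$ and $p_{1*}C_2$ are $1$ and $\ell$ times the fibre. So the sum of these changes over all $z$ is $(1-\ell)/e_\fl$.
\end{proof}

\subsection{The local terms at $N$}
\begin{lemma}\label{lem:hasse}
Let $u:F\to\CC_p$ be split. There are $k_0\geq2$ and $E\in H^0(\cX_u^0,\Omega^{k_0})$ whose reduction $\overline E$ vanishes exactly at the supersingular points and satisfies $p_1^*\overline E=p_2^*\overline E$ for every $\fl$.
\end{lemma}

\begin{proof}
The Hecke correspondences permute the components transitively, so every component has the same positive number of supersingular points. Line bundles of degree zero over a finite field are torsion. Hence some power of $\Omega$ on the special fibre has a section $\overline E$ whose divisor is a positive multiple of the supersingular divisor.

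The quotient $p_1^*\overline E/p_2^*\overline E$ has no zeros or poles. It is thus constant on each component, with values in a finite field independent of $\fl$. A fixed power of $\overline E$ makes all these quotients equal to $1$. This power lifts, because $H^1(\Omega^{k_0})=0$ for $k_0\geq2$.
\end{proof}

\begin{proposition}\label{prop:bad}
Let $r\mid N$ and $v:F_1\to\CC_r$. Let $\Sigma\subset\cT(\CC_r)$ be the orbit of $v\xi$ under the correspondences $T_\fl$.
\\\\
\textup{\textbf{(i)}} If $r\neq p$, then $\Phi_u|_\Sigma$ is a finite sum of eigenfunctions.
\\\\
\textup{\textbf{(ii)}} If $r=p$, then $\Phi_u|_\Sigma$ is a uniform limit of restrictions of elements of $\cR_u$.
\end{proposition}

\begin{proof}
\emph{Suppose first that $u$ is non-split.} Using (S3), lift $v\xi$ to a pair $(\tilde\xi,g_0)$, with $\tilde\xi$ a tangent vector of $\mathcal M$. The rule $(b,g)\mapsto[b\tilde\xi,g]$ defines a continuous Hecke-equivariant map
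\[
\theta:B'^\times\backslash\widehat B'^\times/U^\fr\longrightarrow\cT(\CC_r).
\]
Its source is quasi-compact and its image contains $\Sigma$.

If $r\neq p$, then $\Phi_u\circ\theta$ is locally constant, so it is an automorphic form of weight two on $B'^\times$. Its eigencomponents are combinations of its Hecke translates, so they descend to $\Sigma$. This proves (i).

If $r=p$, the image of $\theta$ is compact, $\Phi_u$ is continuous on it, and $\cR_u$ separates its points. Part (ii) follows from Kaplansky's non-archimedean Stone--Weierstrass theorem \cite{Kap}.

\emph{Suppose next that $u$ is split and $r\neq p$.} The orbit $\Sigma$ lies over a single $W_{u,D}$. By (A2), the isomorphism \eqref{eqn:iso} has a vertical divisor on the smooth scheme $\cW_u$. The correspondences are \'etale on $\cW_u$, so all vectors in $\Sigma$ have the same valuation. Hence $\Phi_u|_\Sigma$ depends only on the geometric component of $X$. It is therefore a sum of eigenfunctions of types $\psi\oplus\psi\varepsilon$.

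\emph{Suppose finally that $u$ is split and $r=p$.} Let $W=W_{u,D}$ and $e$ be as in (A3), and let $E$ be as in Lemma~\ref{lem:hasse}. We may enlarge $m$ whenever convenient.

Each connected component of $W$ has smooth irreducible reduction. After scaling by constants, a unit $\varphi$ on $W$ thus reduces to a unit on $I_D\setminus\Ssing$. It therefore has a divisor $\operatorname{div}\varphi\in\ZZ[\Ssing]^0$, and this construction is Hecke-equivariant.

Since $t_1$ kills $J$, a power of $t_1\cL$ is isomorphic to a power of $\Omega^{k_0}$. The section induced by $e$ is then a unit times a power of $E$. Apply $t_1$ once more, and then the remaining factor of $t$. The operator $t_1$ kills the divisor of the unit, and $T_\fl E/E^{\ell+1}$ reduces to $1$. We conclude that under \eqref{eqn:iso} the section induced by $e$ is
\[
\varphi\,E^{k/k_0},\qquad\text{with }\operatorname{div}\varphi=0.
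\]
The metric vanishes on this section, so
\[
\Phi_u=-\log_p\varphi-\frac k{k_0}\log_pE\qquad\text{over }W.
\]

Let $\mathcal C$ be the uniform closure of the algebra of those restrictions to $\Sigma$ of elements of $\cR_u$ which are bounded. We must show that $\Phi_u\in\mathcal C$. Put $E_1=E/E(v\xi)$. By Lemma~\ref{lem:hasse}, we have $\sup_\Sigma|E_1-1|<1$. Hence $\log_pE$ and $E_1^{-1}$ belong to $\mathcal C$.

The locus $E\neq0$ in $\cX_u$ is affine, and $W$ is a union of connected components of the generic fibre of its completion. So the functions $w/E_1^i$ with $w\in H^0(\Omega^{ik_0})$ are dense in $\cO(W)$. Each of them lies in $\mathcal C$, and so does every element of $\cO(W)$.

Finally, $\operatorname{div}\varphi=0$ means that on each component of $W$ the unit $\varphi$ is a constant times $1+\varphi_1$, with $\|\varphi_1\|<1$. Thus $\log_p\varphi\in\cO(W)$, and $\Phi_u\in\mathcal C$.
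\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hecke}]
For (i), take $s=T_\fl$ in \eqref{eqn:sum}. The Hecke algebra acts semisimply on $J$, so the first term is a fixed finite combination of traces of representations at $\Frob_\fl$. By Proposition~\ref{prop:bad}(i), the same holds for the terms with $r\mid N$ and $r\neq p$.

For $r=p$, choose $w_i\in\cR_u$ converging uniformly to $\Phi_u$ on $\Sigma$. By Lemma~\ref{lem:tau}, we have $(T_\fl w_i)(v\xi)=f_i(\Frob_\fl)$ with $f_i\in\cA_0$. For every $\fl$,
\[
|f_i(\Frob_\fl)-f_{i'}(\Frob_\fl)|\leq\sup_\Sigma|w_i-w_{i'}|.
\]
The Frobenius classes are dense, so the $f_i$ converge uniformly on $G_{F,N}$. Their limit lies in $\cA_0$, and its value at $\Frob_\fl$ is $(T_\fl\Phi_u)(v\xi)$.

For $r\nmid N$ we use Lemma~\ref{lem:good}. If $f_\fl$ is the residue degree, there are $[F_1:F]e_\fl f_\fl$ embeddings $v$ which induce $\fl$. The total contribution to \eqref{eqn:sum} is therefore $C(\ell+1)+k(\ell-1)\log_p\ell$, with $C$ independent of $\fl$. Since $\ell+1$ is the trace of $1\oplus\varepsilon$, this proves (i).

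For (ii), regard each term of \eqref{eqn:sum} as a linear functional of $s\in\ZZ[1/\ell][T_\fl]$. Only finitely many of them are non-zero. Each is a uniform limit of functionals which kill the multiples of a monic polynomial with coefficients in $\overline\ZZ_p$. For the first term this is clear. For $r\nmid N$ the polynomial is $(T_\fl-\ell-1)^2$, by Lemma~\ref{lem:good}. For $r\mid N$ it follows from Proposition~\ref{prop:bad}, since traces of representations are integral.

Modulo such a polynomial and a power of $p$, the sequence $T_\fl^{(n)}$ takes values in a finite ring. It is periodic, because $\ell$ is a $p$-adic unit and so the recurrence is invertible. This proves (ii).
\end{proof}

\section{Heegner points}

\subsection{Choice of the data}\label{subsec:data}
For $\pi,\pi'\in\Pi^U$, set
\[
H_{\pi,\pi'}(y)=(\pi(y),\pi'(y)),\qquad \deg(\pi,\pi')=\deg\,(\pi,\phi\pi')^*\cP .
\]
The form $\deg(\,,\,)$ is symmetric and positive definite. The field $M$ is self-adjoint for it, since the Rosati involution is trivial on $M$. So if $\pi_1,\dots,\pi_d$ are linearly independent over $M$, then
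\begin{equation}\label{eqn:gram}
\det\bigl(\deg(\be\pi_i,\be\pi_j)\bigr)\neq0 .
\end{equation}

The function $H_{\pi,\pi'}$ is a $\CC_p$-linear combination of the heights attached to the bundles $(a\pi,\phi a'\pi')^*\cP$ with $a,a'\in\mathrm{End}(A)$. When these are admissible at $x$, Theorem~\ref{thm:hecke} applies to $H_{\pi,\pi'}$ by linearity, with $\deg(\be\pi,\be\pi')$ in place of $\deg\cL$. They are always admissible if no prime above $p$ splits. In general we use the following lemma.

\begin{lemma}\label{lem:choice}
There are a non-zero parametrization $\pi$ and a CM point $x$ such that all the bundles $(a\pi,\phi a'\pi)^*\cP$ are admissible at $x$.
\end{lemma}

\begin{proof}
Only (A3) needs to be arranged. For each $\fp\mid p$ which splits in $K$, identify $\cO_{B,\fp}$ with $M_2(\cO_{F,\fp})$ and put $n_\fp=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The local components of $\Pi$ at these primes are infinite-dimensional. Hence $\pi=\prod_\fp(n_\fp-1)\pi_0$ is non-zero for some $\pi_0$, and we take $U$ to fix $\pi_0$.

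Let $D_\fp$ be the line fixed by $n_\fp$. The group $\GL_2(F_\fp)$ is doubly transitive on lines, so we can choose $g_\fp$ such that both eigenlines of $g_\fp^{-1}K^\times g_\fp$ are congruent to $D_\fp$ modulo $N$. Put $x=x_g$ with $g=\prod_\fp g_\fp$. By (S2), $vx\in W_{u,D_\fp}$ for every $v$ inducing $\fp$.

Fix $u$ inducing $\fp$, and write $\pi=\pi_1\circ n_\fp-\pi_1$. The map $\pi_1$ extends to a morphism from $\cW_u$ to the N\'eron model of $A$, and $n_\fp$ acts trivially on $I_{D_\fp}$. So $\pi$ vanishes on $I_{D_\fp}\setminus\Ssing$. It therefore maps $W_{u,D_\fp}$ into a closed polydisc of radius less than $1$ in the formal group. After multiplying $\pi$ by a power of $p$, the map $(a\pi,\phi a'\pi)$ sends $W_{u,D_\fp}$ into any prescribed polydisc about the origin.

On a small polydisc, $\cP$ has an analytic generator $e_0$ for which $\lambda_u(e_0)$ is a power series of small norm. The generator $e_0\exp(-\lambda_u(e_0))$ has metric zero, and its pull-back gives (A3).
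\end{proof}

Let $g$ have trivial component at $\fl$. The map $g'\mapsto\pi(x_{gg'})$, for $g'\in B_\fl^\times$, is a function on the tree of $\mathrm{PGL}_2(F_\fl)$, and $T_\fl$ acts on it as the adjacency operator. The orbits of $K_\fl^\times$ on the vertices are indexed by the exponent $n\geq0$ of the conductor of the associated order of $K_\fl$.

Write $\eta=\eta(\fl)$. A vertex of exponent $0$ has $1+\eta$ neighbours of exponent $0$ and $\ell-\eta$ of exponent $1$. A vertex of exponent $n\geq1$ has one neighbour of exponent $n-1$ and $\ell$ of exponent $n+1$. The latter form one orbit under $(\cO_{\fl^n}\otimes\cO_{F,\fl})^\times$.

Choose a ray from the base vertex along which the exponent increases. Let $y_n$ be the corresponding CM points, so that $y_0=x_g$. For $g=1$, we have $P(\fl)=\pi(y_1)$. Heights are Galois-invariant, so $H=H_{\pi,\pi'}$ depends only on the exponent. A direct check for $n=1,2$, followed by induction, gives
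\begin{equation}\label{eqn:tree}
\bigl((T_\fl^{(n)}-(1+\eta)T_\fl^{(n-1)}+\eta\,T_\fl^{(n-2)})H\bigr)(y_0)=\ell^{\,n-1}(\ell-\eta)\,H(y_n)\qquad(n\geq1).
\end{equation}

\subsection{Prime conductors}\label{subsec:prime}
\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)(a) and (b)]
Here $t_0=1$, and we take $x=x_1$. Let $\pi_1,\dots,\pi_d$ be linearly independent over $M$. By \eqref{eqn:tree} with $n=1$ and Theorem~\ref{thm:hecke}(i),
\[
(\ell-\eta)\bigl(H_{\pi_i,\pi_j}(y_1)\bigr)_{i,j}=(\mathbf f+\delta\Delta)(\Frob_\fl).
\]
The entries of $\mathbf f$ lie in $\cA$, and $\Delta$ is invertible by \eqref{eqn:gram}. By Lemma~\ref{lem:chebotarev}, the matrix on the left is invertible for a set of $\fl$ of density one. The case $d=1$ is (a).

For (b), fix a prime $\mathfrak s$ which splits in $K$. The Kirillov model at $\mathfrak s$ contains no eigenvector for $K_{\mathfrak s}^\times$, since its functions vanish at large arguments. So the $K_{\mathfrak s}^\times$-translates of $\pi$ span an infinite-dimensional space. Choose $a_1,\dots,a_d\in K_{\mathfrak s}^\times$ for which the $\pi_i=a_i\pi$ are independent over $M$.

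With $P=P(\fl)$ we have $\pi_i(y_1)=\sigma_{a_i}P$. Hence
\[
H_{\pi_i,\pi_j}(y_1)=\sum_{\chi\in\fX(\fc\fl)}\chi(a_i)\chi(a_j)^{-1}\,(P_\chi,P_{\chi^{-1}}).
\]
Each character contributes a matrix of rank at most one. If the sum is invertible, at least $d$ characters are non-degenerate.
\end{proof}

\subsection{Anticyclotomic towers}\label{subsec:towers}
Let $(\pi,x)$ be as in Lemma~\ref{lem:choice}, or let $\pi$ be arbitrary and $x=x_1$ if no prime above $p$ splits. Put $H=H_{\pi,\pi}$ and let $t\in t_0\TT$. Write the cycle $tx$ as $\sum_in_i\,x_{g_i}$. Choose $\fc$ such that every $g_i$ is trivial outside $N\fc$ and $\widehat\cO_\fc^\times$ fixes every $g_i\pi$.

\begin{proposition}\label{prop:tower}
Let $\fl\nmid N\fc$ have degree one, and put $s_n=(T_\fl^{(n)}tH)(x)$. If $s_n\neq0$ for some $n$, then \eqref{eqn:proportion} holds.
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the set of exponents of $\fl$ in the conductors of the non-degenerate characters in $\bigcup_n\fX(\fc\fl^n)$. We claim that there is a $w$ such that every $w$ consecutive positive integers contain an element of $\mathcal E$.

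Suppose not. Then there are intervals $(m,m+w]$ disjoint from $\mathcal E$, with $m\geq1$ and $w$ arbitrarily large. Fix $i$, and let $P^{(n)}=\be\pi(y_n)$ be the points along the ray starting at $x_{g_i}$. For $m\leq n\leq m+w$ we have
\[
H(y_n)=\sum_{\chi\in\fX(\fc\fl^m)}\bigl(P^{(n)}_\chi,P^{(n)}_{\chi^{-1}}\bigr).
\]
For $\chi\in\fX(\fc\fl^m)$ and $n\geq m$, the Hecke relation gives
\[
\ell P^{(n+1)}_\chi-\iota(a_\fl)P^{(n)}_\chi+P^{(n-1)}_\chi=0 .
\]
Let $\alpha,\beta$ be the roots of $Z^2-\iota(a_\fl)Z+\ell$. On this interval, the sequence $\ell^nH(y_n)$ therefore satisfies the recurrence with polynomial $(Z-1)(Z-\alpha/\beta)(Z-\beta/\alpha)$. Sum over $i$ and use \eqref{eqn:tree}. It follows that $s_n$ satisfies the recurrence with polynomial
\[
R(Z)=(Z-1)^2(Z-\eta)(Z-\alpha/\beta)(Z-\beta/\alpha)
\]
on arbitrarily long intervals.

By Theorem~\ref{thm:hecke}(ii), the sequence obtained by applying $R$ to $(s_n)$ is almost periodic. An almost periodic sequence which vanishes on arbitrarily long intervals is zero. So the recurrence holds on all of $\ZZ$, and $s_n$ is a combination of the sequences $n^iz^n$ with $R(z)=0$.

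On the other hand, \eqref{eqn:symmetry} gives $s_n=-\ell^{n+1}s_{-n-2}$. So $s_n$ is also a combination of the sequences $n^i(\ell/z)^n$ with $R(z)=0$. By the Weil bound, the roots $z$ are algebraic numbers of complex absolute value $1$, whereas the numbers $\ell/z$ have absolute value $\ell$. Linear independence forces $s_n=0$ for all $n$. This contradiction proves the claim.

For every large $n$ there is thus a non-degenerate $\chi\in\fX(\fc\fl^n)$ whose exponent at $\fl$ exceeds $n-w$. Since $F_\fl=\QQ_\ell$, the order of $\chi$ is divisible by $\ell^{\,n-w}$.

Let $L/\QQ_p$ be a finite extension containing the values of $(\,,\,)$ on $A(\overline F)$. The number $(P_\chi,P_{\chi^{-1}})$ is the average of $\chi(\sigma)^{-1}(\sigma P,P)$ over a finite Galois group. So all conjugates of $\chi$ over $L$ are non-degenerate. There are at least $[L(\mu_{\ell^{n-w}}):L]\gg\ell^n$ of them, because $\ell\neq p$. Since $\#\fX(\fc\fl^n)\ll\ell^n$, the proposition follows.
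\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (ii)(c)]
We have $\deg t_0\neq0$, and $\deg(\be\pi,\be\pi)\neq0$ by \eqref{eqn:gram}. By Theorem~\ref{thm:hecke}(i) and Lemma~\ref{lem:chebotarev}, it follows that $(T_\fl t_0H)(x)\neq0$ for a set of $\fl$ of density one.

For (i), choose one such prime $\fl_1$ and put $t=T_{\fl_1}t_0$. Then $s_0\neq0$, and $s_0$ does not depend on $\fl$. So Proposition~\ref{prop:tower} applies to every $\fl\nmid N\fc$ of degree one.

For (ii)(c), take $t=1$. Then $s_1\neq0$ for a set of $\fl$ of density one, and the primes of degree one also have density one.
\end{proof}

\subsection{$p$-adic $L$-functions}\label{subsec:Lp}
\begin{proof}[Proof of Corollary~\ref{cor:Lp}]
We have $P_\chi\neq0$. Nekov\'a\v r's theorem \cite{Nek} says that, in the absence of complex multiplication, the $\chi$-component of the Mordell--Weil group then has rank one. The same holds for $\chi^{-1}$, so the pairing between the two lines is perfect. The Gross--Zagier formula of \cite{YZZ} shows that the root number is $-1$ and that the complex $L$-function has a simple zero.

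The non-vanishing of $P_\chi$ also shows that $\Pi\otimes\chi$ is locally distinguished. It is ordinary, and it is not exceptional because the reduction above $p$ is good. Under these three conditions, \cite[Theorem~B]{Dis3} expresses $(P_\chi,P_{\chi^{-1}})$ as a multiple of the cyclotomic derivative of the $p$-adic $L$-function at $\chi$. The derivative is therefore non-zero, while the value vanishes by the sign. This proves (i).

By \cite[Theorem~A]{Dis1}, the $p$-adic $L$-function is a bounded function on the space of $p$-adic characters of $K$ of fixed tame level. So its cyclotomic derivative at $\chi\psi$ is a bounded power series in $\psi$. This series is non-zero at $\psi=1$, and (ii) follows from the Weierstrass preparation theorem.
\end{proof}

\end{document}
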